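# An Abel theorem for the Kuznetsov component of a cubic threefold and the rationality of its Abel–Jacobi fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a smooth complex cubic threefold, and let $M$ be a moduli space of stable objects of primitive class in its Kuznetsov component, with $\dim M\ge 23$. Our first main result is an analogue of Abel's theorem: over every field $K\supset\mathbb C$, the $R$-equivalence classes of $M(K)$ correspond bijectively to the elements of $K_0(\mathcal Ku(Y_K))$ of the given numerical class. We apply it to the general fibre $N$ of the Abel–Jacobi map $M\to J(Y)$. This Fano manifold is unirational and has the same zero-cycles as $Y$ over every field. It is retract rational if and only if the minimal class of $J(Y)$ is algebraic. For very general $Y$ it is not stably rational, and its stable birational class determines $Y$. The key ingredient is a lifting theorem for stable objects over semilocal rings.

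## Introduction

Abel's theorem says that two effective divisors on a curve $C$ are joined by a rational curve in a symmetric power exactly when they have the same class in $\operatorname{Pic}(C)$. For stable vector bundles of coprime rank and degree, King and Schofield [KiS] proved that the fibres of the determinant map are rational. Since $K_0(C)=\mathbb Z\oplus\operatorname{Pic}(C)$, in both cases the class in the Grothendieck group is the only obstruction to moving in a rational family.

Let $Y\subset\mathbb P^4$ be a smooth cubic threefold, with semi-orthogonal decomposition
$$D^b(Y)=\langle\mathcal Ku(Y),\mathcal O_Y,\mathcal O_Y(1)\rangle .$$
The Kuznetsov component $\mathcal Ku(Y)$ determines $Y$ [BMMS], and it behaves in many ways like a curve whose Jacobian is the intermediate Jacobian $J(Y)$. It can be studied through Hodge theory, Bridgeland moduli spaces or Chow theory. These approaches are compared in the equivariant setting in [CHLZZ], where each leads back to the invariant part of $J(Y)$. In this article we show that the moduli spaces also compute the integral Chow theory of $\mathcal Ku(Y)$ over every field, including the torsion that obstructs stable rationality of $Y$.

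Let $v$ be a primitive numerical class and $M=M(v)$ the moduli space of stable objects of class $v$. Assume that $\dim M\ge23$, which excludes finitely many $v$. Li, Lin, Pertusi and Zhao [LLPZ, Theorem 1.4] proved that $M$ is smooth, projective and irreducible, and that the general fibre $N$ of the Abel–Jacobi map $M\to J(Y)$ is Fano. They also proved that the stable birational class of $N$ depends neither on $v$ nor on the general fibre chosen. They left open whether $N$ is unirational. Whether $N$ is stably birational to $Y$ is [Pe, Question 5.31].

Two $K$-points of a projective variety are *$R$-equivalent* if they are joined by a chain of maps from $\mathbb P^1_K$. Write $K_0(\mathcal Ku(Y_K))_v$ for the set of elements of numerical class $v$.

**Theorem 0.1** (= Theorem 4.3). *For every field $K\supset\mathbb C$, the map*
$$M(K)/R\longrightarrow K_0(\mathcal Ku(Y_K))_v,\qquad E\mapsto[E],$$
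*is a bijection.*

### 0.1. Chow theory of the Abel–Jacobi fibres

Let $A_0$ denote the Chow group of zero-cycles of degree zero.

**Theorem 0.2** (= Theorem 5.2). *Fix a point of $N(\mathbb C)$. For every field $K\supset\mathbb C$ there are natural bijections*
$$N(K)/R\;\cong\;A_0(N_K)\;\cong\;A_0(Y_K).$$

This answers [Pe, Question 5.31] at the level of zero-cycles. It also implies that $Y$ has bounded $\mathrm{CH}_0$ in the sense of [V2, Definition 1.6]; see Corollary 5.3.

### 0.2. Rationality of the Abel–Jacobi fibres

A variety is *retract rational* if the identity of a dense open subset factors through an open subset of an affine space. A smooth projective retract rational variety has a decomposition of the diagonal. For $N$ the converse holds. Let $\theta$ be the principal polarization of $J(Y)$.

**Theorem 0.3** (= Theorem 6.1). *The variety $N$ is unirational, and the following are equivalent:*

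1. *$N$ is retract rational;*
2. *$N$ has a decomposition of the diagonal;*
3. *$Y$ has a decomposition of the diagonal;*
4. *the class $\theta^4/4!$ on $J(Y)$ is algebraic.*

The equivalence of (3) and (4) is due to Voisin [V1], who also showed that they hold on a non-empty countable union of subvarieties of codimension at most $3$ in moduli. They fail for very general $Y$ by Engel, de Gaay Fortman and Schreieder [EGS]. So the analogue of the King–Schofield theorem is false for $\mathcal Ku(Y)$. Together with [V3], we obtain a Torelli theorem instead.

**Corollary 0.4** (= Corollary 6.2). *Let $Y$ be very general. Then $N$ is not stably rational. If $N$ is stably birational to the corresponding fibre $N'$ for a smooth cubic threefold $Y'$, then $Y\cong Y'$.*

**Remark 0.5.** We do not prove that $N$ is stably birational to $Y$. When $\dim M=8$ the general fibre is birational to $Y$ (see [IM], [LLPZ]), but our method does not reach that case. By Theorem 0.3, a positive answer would imply that every cubic threefold with a decomposition of the diagonal is retract rational. Stably rational examples were found in [TZ].

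### 0.3. Lifting stable objects

All these results follow from Theorem 3.1: a generic stable object over the residue fields of a semilocal ring lifts to the ring as soon as some stable object with the same class in $K_0$ does. We first show that all relations in $K_0$ come from objects whose phases lie in a short interval, where extensions are unobstructed. This gives lifts of $E\oplus Z$ and of $Z$ for some auxiliary object $Z$. The main step is to cancel $Z$. For this we enlarge $E$ by reversible modifications until it is much larger than $Z$, and then recover it as the cone of an unobstructed morphism.

The modifications in Proposition 2.7 are those behind the stable birational equivalences of [LLPZ]; we prove the form we need. Lemma 2.1 is an analogue of Faltings' cohomological criterion for semistability [Fa]. We use Heller's description of relations in $K_0$ [He] and Saltman's approach to retract rationality by lifting [Sa]. Earlier results in the spirit of Theorems 0.1 and 0.2 are those of [CC] for conic bundle surfaces and of [MZ] for moduli spaces on K3 surfaces.

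### 0.4. Organization of the article

Section 1 recalls stability conditions on $\mathcal Ku(Y)$. Section 2 studies morphisms and extensions between general objects. We prove the lifting theorem in Section 3 and Theorem 0.1 in Section 4. Sections 5 and 6 treat zero-cycles and rationality. Throughout, $K$ is a field containing $\mathbb C$, and $k$ is a finite product of such fields. Conditions on objects over $k$ are imposed on each factor.

## 1. Stability conditions on the Kuznetsov component

In this section we fix notation and collect the known results that we use. For a $\mathbb C$-algebra $R$, let $\mathcal Ku_R\subset\operatorname{Perf}(Y_R)$ be the right orthogonal of $\mathcal O$ and $\mathcal O(1)$.

### 1.1. Phases and Serre duality

The rotation functor $\mathsf O(E)=\mathbb L_{\mathcal O}(E(1))$ is an autoequivalence with $\mathsf O^3\cong[2]$, and the Serre functor is $\mathsf O[1]$ [Ku]. Put $\rho=\mathsf O^{-1}[1]$, so that $\rho^2\cong\mathsf O$ and $\rho^3\cong[1]$. Serre duality reads
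$$\operatorname{Ext}^1(A,B)\cong\operatorname{Hom}(B,\rho^2A)^*,\qquad \operatorname{Ext}^{2+i}(A,B)\cong\operatorname{Hom}(\rho B[i],A)^*.\tag{1.1}$$

We use the stability condition of [BLMS], which is Serre-invariant [PY]. We measure phases in degrees, so that $[1]$ adds $180^\circ$. After acting by $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$, the functor $\rho$ adds $60^\circ$ to all phases, and the ideal sheaf $I_\ell$ of a line has central charge $1$ and phase $0^\circ$.

The central charge then identifies the numerical Grothendieck group with $\mathbb Z[\zeta]$, where $\zeta=e^{\pi i/3}$. We write $(a,b)$ for $a+b\zeta$. The Euler form is
$$\chi(v,w)=\tfrac2{\sqrt3}\,|v|\,|w|\sin(\arg w-\arg v-60^\circ).$$
In particular,
$$\chi(v,w)<0\quad\text{if}\quad-120^\circ<\arg w-\arg v<60^\circ.\tag{1.2}$$
The *phases* of an object are those of its Harder–Narasimhan (HN) factors, and $\phi^\pm$ denote the largest and smallest. By (1.1),
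$$\operatorname{Ext}^{\ge2}(A,B)=0\quad\text{if}\quad\phi^+(A)<\phi^-(B)+60^\circ.\tag{1.3}$$

### 1.2. Moduli spaces

We use the following facts.

**(M1)** The stability condition extends to $\mathcal Ku_K$, compatibly with field extensions. Having all phases in a given interval is an open condition in families [BLM+].

**(M2)** For $v\neq0$, the stack $\mathcal M(v)$ of semistable objects of class $v$ and given phase is non-empty, smooth and irreducible of dimension $-\chi(v,v)$. For primitive $v$, its moduli space $M(v)$ is smooth and projective [LLPZ, Theorems 1.1 and 1.4, and the remark following the latter]. It has a universal object because $\chi$ is unimodular.

**(M3)** The second Chern class identifies the numerically trivial part of $K_0(\mathcal Ku(Y))$ with $J(Y)(\mathbb C)$, on which $\rho$ acts by $-1$. If $|v|=1$, the stable objects are the $\rho^iI_\ell$, and the image of $M(v)$ is a surface generating $J(Y)$ [PY]. If $|v|=\sqrt3$, the image is a theta divisor, and up to a power of $\rho$ the general object is a line bundle on a general hyperplane section [BBF+].

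For an interval $I$, let $\mathcal M_I(v)$ be the stack of objects of class $v$ with phases in $I$.

**Lemma 1.1.** *If $I$ has length less than $120^\circ$, the semistable objects are dense in $\mathcal M_I(v)$. In particular this stack, if non-empty, is irreducible of dimension $-\chi(v,v)$.*

*Proof.* Its objects have self-extensions only in degrees $0,1,2$. By obstruction theory, every component has dimension at least $-\chi(v,v)$. There are finitely many HN types $(v_1,\dots,v_r)$, listed by decreasing phase. By (1.3), the corresponding stratum has dimension
$$-\sum_{i\le j}\chi(v_j,v_i)=-\chi(v,v)+\sum_{i<j}\chi(v_i,v_j).$$
For $r\ge2$ this is less than $-\chi(v,v)$, by (1.2). ∎

### 1.3. Conventions

An object of $\mathcal Ku_R$ is *constant* if it is pulled back from $\mathcal Ku(Y)$.

Fix a countable algebraically closed subfield $k_0\subset\mathbb C$ over which $Y$ and all the stacks above are defined. Let $k_0\subset L\subset K$ with $L$ countable. A $K$-point of an irreducible stack over $L$ is *$L$-generic* if it lies over the generic point. *Generic* means $k_0$-generic.

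To *choose generically* a constant object or a morphism is to choose it $L$-generic, for a countable field $L$ over which all earlier data are defined. Since $\mathbb C$ is uncountable, this is always possible, simultaneously on all factors of $k$.

Reversing all arrows and replacing each phase $\phi$ by $60^\circ-\phi$ preserves (1.1)–(1.3), (M1) and (M2). Statements deduced from these have *duals* with the same proofs.

## 2. General objects and free triangles

In this section we construct modifications by constant objects that are unobstructed in both directions.

### 2.1. Modifications by large objects

**Lemma 2.1.** *Let $X\in\mathcal Ku_K$ be semistable of phase $\psi$, and let $w$ be a class of phase $\phi<\psi+60^\circ$. For $n\gg0$ and general $W\in\mathcal M(nw)$ we have $\operatorname{Hom}(X,W)=0$.*

*Proof.* We may assume that $K$ is algebraically closed and that $\psi\le\phi$. Fix $\epsilon>0$ with $\phi+\epsilon<\psi+60^\circ$. Work in the heart of objects with phases in $(\psi-60^\circ,\psi+120^\circ]$.

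Let $Q_0$ be the image of a non-zero map $X\to W$. Its phases lie in $[\psi,\phi]$, and those of the kernel lie in $(\psi-60^\circ,\psi]$. Projecting classes to the direction $\psi$ gives $|[Q_0]|\le2|[X]|$.

Let $Q\subset W$ be the preimage of the part of $W/Q_0$ with phases greater than $\phi+\epsilon$. Then $Q$ has phases in $[\psi,\phi]$, and $W/Q$ has phases in $[\phi,\phi+\epsilon]$. The component of $[Q/Q_0]$ perpendicular to $w$ is at most $|[Q_0]|$, and the phases of $Q/Q_0$ lie in $(\phi+\epsilon,\phi+120^\circ]$. So $q=[Q]$ belongs to a finite set independent of $n$ and $W$. In particular $c=nw-q\ne0$ for large $n$.

By Lemma 1.1 and (1.3), the stack of such extensions has dimension
$$-\chi(q,q)-\chi(c,c)-\chi(c,q)=\dim\mathcal M(nw)+\chi(q,c).$$
It is representable over $\mathcal M(nw)$, and $\chi(q,c)<0$ by (1.2). So it does not dominate. ∎

Combining the lemma, its dual and (1.1), we obtain the following.

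**(2.1)** If $X$ has phases in $(\phi-120^\circ,\phi+60^\circ)$, then $\operatorname{RHom}(W,X)$ is concentrated in degree $1$ for $n\gg0$ and general $W\in\mathcal M(nw)$.

Here $W$ can be taken constant, since constant objects are dense in $\mathcal M(nw)_K$.

**Lemma 2.2.** *Let $A,B\in\mathcal Ku_k$ have phases in $(\phi-120^\circ,\phi+60^\circ)$, and let $\epsilon>0$. There are a constant object $W$, with phases within $\epsilon$ of $\phi$ and $|[W]|>1/\epsilon$, and a class $e\in\operatorname{Ext}^1(W,A)$, such that $\operatorname{RHom}(W,A\oplus B)$ is concentrated in degree $1$ and*
$$\operatorname{Hom}(A,B)\to\operatorname{Ext}^1(W,B),\qquad f\mapsto f\circ e,$$
*is injective.*

*Proof.* Let $f\colon A\to B$ be non-zero. Choose a lattice direction $\phi'$ very close to $\phi$ such that $\operatorname{Cone}(f)$ has no phase congruent to $\phi'+60^\circ$ modulo $180^\circ$. Form the kernel, image and cokernel of $f$ in the heart with phases in $(\phi'-120^\circ,\phi'+60^\circ]$. Their phases lie in the open interval.

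By (2.1) there is an arbitrarily large constant $W_f$ of phase $\phi'$ such that $\operatorname{RHom}(W_f,-)$ is concentrated in degree $1$ on all three. The image of $\operatorname{Ext}^1(W_f,A)\to\operatorname{Ext}^1(W_f,B)$ is then $\operatorname{Ext}^1(W_f,\operatorname{im}f)$, which is non-zero by (1.2). Hence $f\circ e_f\neq0$ for some $e_f$.

Since $\operatorname{Hom}(A,B)$ has finite length, a finite direct sum of such pairs $(W_f,e_f)$ works. If $\operatorname{Hom}(A,B)=0$, use (2.1) directly. ∎

**Definition 2.3.** A triangle $A\to X\to W$ is *free* if

- $\operatorname{RHom}(A,X)$ is concentrated in degree $0$;
- $\operatorname{RHom}(W,A)$ is concentrated in degree $1$;
- each of $X$ and $W$ has its phases in an interval of length less than $120^\circ$.

Fix $A$, the classes $w$ and $x=w+[A]$, and the two intervals $I$ and $I'$. Free triangles form an open substack of the vector bundle with fibre $\operatorname{Ext}^1(W,A)$ over an open part of $\mathcal M_I(w)$. They also form an open substack of the vector bundle with fibre $\operatorname{Hom}(A,X)$ over an open part of $\mathcal M_{I'}(x)$. Both bundles are geometrically irreducible by Lemma 1.1. This proves the following.

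**(2.2)** Suppose that $A$ is defined over $L$ and that one free triangle of the given classes exists. A generically chosen extension of an $L$-generic $W$ by $A$ gives a free triangle in which $X$ is semistable and $L$-generic. The same holds for the cone $W$ of a generically chosen map from $A$ to an $L$-generic $X$.

**Proposition 2.4.** *Let $A\in\mathcal Ku_k$ have the same class on all factors and phases in $(\phi-120^\circ,\phi-60^\circ)$. Let $C$ have phases in $(\phi-120^\circ,\phi+60^\circ)$. There are arbitrarily long classes $w$, of phase arbitrarily close to $\phi$, with the following property. If a constant $W\in\mathcal M(w)$ and an extension $A\to X\to W$ are chosen generically, then the triangle is free, $\operatorname{RHom}(W,C)$ is concentrated in degree $1$, and $X$ is semistable and generic over any prescribed countable field.*

*Proof.* Apply Lemma 2.2 with $B=\rho^2A\oplus C$ and small $\epsilon$. The resulting extension $X$ satisfies $\operatorname{Hom}(X,\rho^2A)=0$, so $\operatorname{Ext}^1(A,X)=0$. Its phases lie in $[\phi^-(A),\phi+\epsilon]$, which has length less than $120^\circ$. The groups $\operatorname{Ext}^i(A,X)$ vanish for $i<0$ by comparison of phases, and for $i\ge2$ by (1.3). So the triangle is free. Conclude by (2.2) and semicontinuity. ∎

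### 2.2. Modifications by small objects

A stable object is *small* if its class has length $1$ or $\sqrt3$. There is one such class for each phase in $30^\circ\mathbb Z$.

**Lemma 2.5.** *Let $(G,G')$ be a general pair of small objects with $\phi(G')-\phi(G)\le60^\circ$. Then $\operatorname{Hom}(G,G')=0$.*

*Proof.* We may assume that the difference of phases is $30^\circ$ or $60^\circ$. Let $g,g'$ be the classes, and let $C$ be the cone of a non-zero map. The classes of the HN factors of $C$ lie in the real cone spanned by $g'$ and $-g$, and their sum is $g'-g$.

These classes cannot be $-g$ and $g'$. Otherwise the first HN factor would map isomorphically to $G[1]$ and split the triangle.

Suppose that one of $g,g'$ has length $1$. Then they form a basis of the lattice, so $C$ is semistable, with a class of length $1$. By (M3), $[C]$ varies in a surface in $J(Y)$. But $[G']-[G]$ sweeps out a variety of dimension at least $3$, since both Abel–Jacobi images generate $J(Y)$.

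Suppose that both have length $\sqrt3$. Their parallelogram has two interior lattice points, each of length $1$. So $C$ is either small or has two HN factors with classes of length $1$. Thus $[C]$ varies in dimension at most $4$, while $[G']-[G]$ sweeps out $J(Y)$.

In both cases a general pair admits no non-zero map. ∎

Consequently, for a general pair with $\phi(G')-\phi(G)=90^\circ$, both $\operatorname{Hom}(G,G')$ and $\operatorname{Hom}(G',G[1])$ are one-dimensional.

**Lemma 2.6.** *Let $G$ be a general small object. As $G'$ runs through general small objects of phase $\phi(G)+90^\circ$, the composites $G\to G'\to G[1]$ span $\operatorname{Ext}^1(G,G)$.*

*Proof.* Let $P\in\mathcal Ku(Y)$ be a line bundle on a hyperplane section $S$ as in (M3). Let $\ell$ be a line meeting $S$ transversally at a point $p$. Since $P$ is right orthogonal to $\mathcal O$ and $\mathcal O(1)$,
$$\operatorname{RHom}(I_\ell,P)=\operatorname{RHom}(\mathcal O_\ell,P)[1],\qquad \operatorname{RHom}(\mathsf OI_\ell,P)=\operatorname{RHom}(\mathcal O_\ell(1),P)[1].$$
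Both are computed locally at $p$ and are one-dimensional in degree $1$. In particular $P$ has class $(1,1)$ and phase $30^\circ$.

Let $f\colon P\to\mathsf OI_\ell$ and $g\colon\mathsf OI_\ell\to P[1]$ be non-zero. Up to powers of $\rho$, the composites in the statement are $g\circ f$ and $f[1]\circ g$.

A linear form $h$ defines a natural transformation $h\colon\mathrm{id}\to\mathsf O$. By the formulas above, $g\circ h\in\operatorname{Ext}^1(I_\ell,P)$ is non-zero exactly when $h(p)\ne0$. For any object $E$, the Serre trace gives a linear map
$$t_E\colon\operatorname{Ext}^1(E,E)\to H^0(\mathcal O_Y(1))^*,\qquad t_E(\xi)(h)=\operatorname{tr}(\xi\circ h_{\mathsf O^{-1}E}).$$
By naturality of $h$, each of $t_P(g\circ f)(h)$ and $t_{\mathsf OI_\ell}(f[1]\circ g)(h)$ is the Serre pairing of $g\circ h$ with a generator of the dual line. So both composites are sent to non-zero vectors representing $p\in\mathbb P^4$.

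As $\ell$ varies, these vectors span a space of dimension $4=\operatorname{ext}^1(P,P)$. As $P$ varies, they span a space of dimension $2=\operatorname{ext}^1(I_\ell,I_\ell)$. ∎

Put
$$\mathcal S=\{(a,b): a>b\ge1,\ a+b\ge6\}.$$
Classes in $\mathcal S$ are given their phase in $(0^\circ,30^\circ)$. Call two of them *adjacent* if they differ by $(1,-1)$ or $(1,-2)$. These are the small classes of phases $-60^\circ$ and $-90^\circ$.

The resulting graph is connected. Indeed, every class with $a+b=s$ is connected to $(s-1,1)$, which is adjacent to $(s-2,3)$.

**Proposition 2.7.** *Let $g=(1,-1)$ or $(1,-2)$, and let $G$ be a generically chosen constant object of class $g$.*

1. *If $Z$ is generic of class in $\mathcal S$, then $\operatorname{RHom}(G,Z)$ is concentrated in degree $0$ and $\operatorname{RHom}(Z,G)$ in degree $1$.*
2. *If $w$ and $x=w+g$ lie in $\mathcal S$, there is a free triangle $G\to X\to W$ of these classes. Hence (2.2) applies.*

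*Proof.* Let $D_{a,b}$ be a direct sum of $a-b$ general small objects of phase $0^\circ$ and $b$ of phase $30^\circ$. By Lemma 2.5 and (1.1), it satisfies the conclusion of (1). Lemma 1.1 and semicontinuity give (1).

For (2), first let $g=(1,-1)$ and $w=(a,b)$, so that $b\ge2$. Take $W=D_{a,b}$ and an extension class that is non-zero on two summands of phase $30^\circ$. In the exact sequence
$$\operatorname{Hom}(G,W)\to\operatorname{Ext}^1(G,G)\to\operatorname{Ext}^1(G,X)\to0,$$
the first map is onto by Lemma 2.6. The phases of $X$ lie in $[-60^\circ,30^\circ]$, and the triangle is free.

Now let $g=(1,-2)$ and $x=(a,b)$, so that $a-b\ge4$. Take $X=D_{a,b}$ and a map $G\to X$ that is non-zero on four summands of phase $0^\circ$. In the exact sequence
$$\operatorname{Ext}^1(X,G)\to\operatorname{Ext}^1(G,G)\to\operatorname{Ext}^2(W,G)\to0,$$
the first map is onto by Lemma 2.6. The phases of $W$ lie in $[0^\circ,90^\circ]$, and the triangle is free. ∎

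## 3. A lifting theorem

In this section $R$ is a noetherian semilocal domain containing $\mathbb C$, and $k$ is the product of its residue fields. We say that $X\in\mathcal Ku_k$ *lifts with class* $\mu\in K_0(\mathcal Ku_R)$ if it is the reduction of an object of $\mathcal Ku_R$ of class $\mu$. By (M1), a lift of a semistable object is a family of semistable objects.

**Theorem 3.1.** *Let $v\in\mathcal S$, and let $E,E'\in\mathcal M(v)(k)$ have the same class in $K_0(\mathcal Ku_k)$. If $E$ is generic and $E'$ lifts with class $\xi$, then $E$ lifts with class $\xi$.*

We use the following principle repeatedly. It holds because the top cohomology of a perfect complex commutes with base change.

**(3.1)** If $A$ and $B$ lift with classes $\alpha$ and $\beta$, and $\operatorname{Ext}^{>0}(A,B)=0$, then the cone of any map $A\to B$ lifts with class $\beta-\alpha$.

In particular, extensions of a liftable $W$ by a liftable $A$ lift whenever $\operatorname{Ext}^{\ge2}(W,A)=0$.

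### 3.1. The Grothendieck group

Let $\mathcal W_K\subset\mathcal Ku_K$ be the exact category of objects with phases in $[0^\circ,30^\circ]$. By (1.3), $\operatorname{Ext}^{\ge2}$ vanishes between its objects.

**Lemma 3.2.** *The map $K_0(\mathcal W_K)\to K_0(\mathcal Ku_K)$ is an isomorphism.*

*Proof.* Let $\mathcal A$ be the heart with phases in $(-90^\circ,90^\circ]$. Let $\mathcal T\subset\mathcal A$ be the torsion class with phases in $[0^\circ,90^\circ]$. Put $\deg(a,b)=b$, and fix a stable $G$ of class $(2,1)$.

We claim that every $X\in\mathcal A$ embeds in an object of $\mathcal T$. Let $T$ be its torsion part, and suppose that $F=X/T$ is non-zero, so that $\deg F<0$. We have $\operatorname{Ext}^1(G,F)\ne0$ by (1.2), and $\operatorname{Ext}^2(G,T)=0$ by (1.3). So there is an extension $0\to X\to X'\to G\to0$ whose pushout to $F$ does not split.

Let $F'$ be the torsion-free quotient of $X'$. The map $F\to F'$ has torsion-free kernel, and its cokernel is a quotient of $G$. It is not an isomorphism, as that would split the pushout. Hence $\deg F'>\deg F$, and the claim follows by induction.

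Since $\mathcal T$ is closed under extensions and quotients, the dual resolution theorem [Qu] gives $K_0(\mathcal T)=K_0(\mathcal A)=K_0(\mathcal Ku_K)$.

Now apply the dual argument to the part of $X\in\mathcal T$ with phases in $(30^\circ,90^\circ]$, using the function $b-a$ and extensions $0\to G\to X'\to X\to0$. It writes $X$ as a quotient of an object of $\mathcal W_K$ by an iterated extension of copies of $G$. A subobject of an object of $\mathcal W_K$ that lies in $\mathcal T$ lies in $\mathcal W_K$. So the resolution theorem gives $K_0(\mathcal W_K)=K_0(\mathcal T)$. ∎

**Lemma 3.3.** *For every $U\in\mathcal W_K$ there is $U'\in\mathcal W_K$ such that $U\oplus U'$ is the fibre, at a $K$-point, of a family of objects of $\mathcal W$ over some $\mathbb A^n_{\mathbb C}$. Consequently, every object of $\mathcal W_k$ is a direct summand of a liftable object of $\mathcal W_k$.*

*Proof.* Spread $U$ out to a family $\mathcal U$ of objects of $\mathcal W$ over a smooth affine variety $T$ with $\mathbb C(T)\subset K$. A Noether normalization $\pi\colon T\to\mathbb A^n$ is finite, flat and generically étale. The geometric fibres of $\pi_*\mathcal U$ are iterated extensions of fibres of $\mathcal U$, so they lie in $\mathcal W$. The fibre at $\operatorname{Spec}K\to T\to\mathbb A^n$ has $U$ as a direct summand.

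For the last assertion, lift such a point of $\mathbb A^n$ to an $R$-point, separately for each factor of $k$. Then take the direct sum of the resulting families. ∎

### 3.2. Cancellation

**Lemma 3.4.** *Let $E,Z\in\mathcal W_k$, where $Z$ has the same class on all factors. There are constant semistable objects $A,W$ and triangles*
$$A\to B\to Z,\qquad B\to Z'\to W$$
*such that:*

1. *$B$ is semistable, and $A$ and $B$ have phases arbitrarily close to $-75^\circ$;*
2. *$\operatorname{RHom}(B,Z)$ is concentrated in degree $0$;*
3. *$\operatorname{RHom}(E\oplus Z,A)$ and $\operatorname{RHom}(W,E\oplus B)$ are concentrated in degree $1$;*
4. *$Z'$ has class in $\mathcal S$ and is generic over a countable field of definition of $E$.*

*Proof.* Apply the dual of Proposition 2.4 to $Z$, with $\phi=-75^\circ$ and $C=E$. Then apply Proposition 2.4 to $B$, with $\phi=15^\circ$ and $C=E$. ∎

**Proposition 3.5.** *Let $E\in\mathcal M(v)(k)$ be generic, with $v\in\mathcal S$, and let $Z\in\mathcal W_k$. If $Z$ lifts with class $\mu$ and $E\oplus Z$ lifts with class $\xi+\mu$, then $E$ lifts with class $\xi$.*

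*Proof.* *Step 1: we may assume that the pair $(E,Z)$ is generic.* Apply Lemma 3.4. By (3.1), the objects $B$ and $E\oplus B$ lift, being extensions of $Z$ and $E\oplus Z$ by $A$. Then $Z'$ and $E\oplus Z'$ lift, being extensions of $W$ by $B$ and $E\oplus B$. The classes of the two lifts still differ by $\xi$. So we may assume that $(E,Z)$ is a generic point of $\mathcal M(v)\times\mathcal M(z)$ for some $z\in\mathcal S$.

*Step 2: we may replace $v$ by any class in $\mathcal S$.* It suffices to treat an adjacent class $v_1$. Proposition 2.7 gives a free triangle $G\to E_1\to E$ or $G\to E\to E_1$, with $G$ constant, such that $(E_1,Z)$ is generic in $\mathcal M(v_1)\times\mathcal M(z)$. Put $\xi_1=\xi\pm[G]$ accordingly.

By Proposition 2.7(1) and (3.1), $E_1\oplus Z$ lifts with class $\xi_1+\mu$. Since the triangle is free, a lift of $E_1$ with class $\xi_1$ gives a lift of $E$ with class $\xi$.

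*Step 3: the choice of $v$.* Consider tuples $(E,Z,A,e,e')$ of given classes, where $\operatorname{RHom}(E\oplus Z,A)$ is concentrated in degree $1$, $e\in\operatorname{Ext}^1(E,A)$ and $e'\in\operatorname{Ext}^1(Z,A)$. Let $B$ be the extension of $Z$ by $A$ defined by $e'$. Let $X$ be the extension of $E\oplus Z$ by $A$ defined by $(e,e')$. There is a triangle
$$B\to X\to E\tag{3.2}$$
whose class is the image of $e$ in $\operatorname{Ext}^1(E,B)$.

We claim that, given $z$, there is such a tuple over $\mathbb C$ with $\operatorname{Ext}^{>0}(B,X)=0$, where $Z$ and $A$ are semistable and $E\in\mathcal W$ has class in $\mathcal S$.

Take any $Z\in\mathcal M(z)(\mathbb C)$, and take $A\to B\to Z$ from Lemma 3.4. Since $\operatorname{Hom}(Z,\rho^2B)=\operatorname{Ext}^1(B,Z)^*=0$, the restriction map
$$\operatorname{Hom}(B,\rho^2B)\to\operatorname{Hom}(A,\rho^2B)$$
is injective. Apply Lemma 2.2 to $A$ and $\rho^2B$ with $\phi=15^\circ$, and call the resulting pair $(E,e)$. Then $\operatorname{Hom}(E,\rho^2B)=0$, and the connecting map $\operatorname{Hom}(B,\rho^2B)\to\operatorname{Ext}^1(E,\rho^2B)$ of (3.2) is injective. Hence
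$$\operatorname{Ext}^1(B,X)=\operatorname{Hom}(X,\rho^2B)^*=0.$$
The higher groups vanish by (1.3). This proves the claim.

*Step 4: conclusion.* By Step 2, we may assume that $v$ is the class of the object $E$ found in Step 3. Tuples of these classes form an irreducible stack by Lemma 1.1, so the generic tuple satisfies $\operatorname{Ext}^{>0}(B,X)=0$.

Complete our generic pair $(E,Z)$ to a generic tuple with $A$ constant. By (3.1), $B$ lifts with class $\mu+[A]$ and $X$ lifts with class $\xi+\mu+[A]$. Applying (3.1) to (3.2), we find that $E$ lifts with class $\xi$. ∎

*Proof of Theorem 3.1.* By Lemma 3.2, $[E]=[E']$ in $K_0(\mathcal W_k)$. Write this equality as a combination of defining relations, and take the direct sum of the relations of each sign. We obtain exact sequences $0\to U_i\to D_i\to V_i\to0$ in $\mathcal W_k$, for $i=1,2$, and an isomorphism
$$E\oplus Z\cong E'\oplus Z',\qquad Z=D_1\oplus U_2\oplus V_2,\quad Z'=D_2\oplus U_1\oplus V_1 .$$
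Both $Z$ and $Z'$ are extensions of $V=V_1\oplus V_2$ by $U=U_1\oplus U_2$.

By Lemma 3.3, after adding the same summands to $Z$ and $Z'$, we may assume that $U$ and $V$ lift. By (3.1), $Z$ and $Z'$ then lift with the same class $\mu$. So $E\oplus Z\cong E'\oplus Z'$ lifts with class $\xi+\mu$, and Proposition 3.5 applies. ∎

## 4. Bridgeland moduli spaces and the Grothendieck group

In this section we prove Theorem 0.1. From now on $v$ is primitive and $M=M(v)$ has dimension $1+|v|^2\ge23$.

After applying a power of $\rho$, we have $v=(a,b)$ with $a,b\ge1$, $a\ne b$ and $a+b\ge6$. The statements of Lemmas 2.5 and 2.6 are self-dual, so the case $a<b$ follows from the duals of all the arguments. We therefore assume that $v\in\mathcal S$.

We use two standard facts on $R$-equivalence for smooth projective varieties. It specializes along discrete valuation rings [Ko]. A rational map induces maps on $R$-equivalence classes over all field extensions; these depend only on the $R$-class of the map at the generic point and are compatible with composition [KaS].

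Classes in $K_0$ specialize too. If two families over a smooth variety have the same class at the generic point, they have the same class at every point. In particular $[E]$ depends only on the $R$-class of $E$.

**Lemma 4.1.** *If $E,E'\in M(K)$ have the same class in $K_0(\mathcal Ku_K)$ and $E$ is generic, then they are $R$-equivalent.*

*Proof.* Suppose first that $E'$ is also generic. Let $R$ be the semilocal ring of $\mathbb A^1_K$ at $0$ and $1$. The point $(E',E')\in M(K\times K)$ lifts to $R$, so $(E,E')$ lifts by Theorem 3.1. This gives a rational curve through $E$ and $E'$.

In general, choose an arc $\mathcal E'\in M(K[[t]])$ through $E'$ whose generic fibre is generic. By Theorem 3.1, $E$ lifts to an arc $\mathcal E$ with $[\mathcal E]=[\mathcal E']$. The two generic fibres are $R$-equivalent by the first case, and we specialize. ∎

**Lemma 4.2.** *For every $\xi\in K_0(\mathcal Ku_K)_v$ there are a generic $E\in M(K)$ and a constant class $\delta\in J(Y)(\mathbb C)$ with $[E]=\xi+\delta$.*

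*Proof.* By Lemma 3.2, $\xi=[Z_0]-[U]$ with $Z_0,U\in\mathcal W_K$. For $U'$ as in Lemma 3.3, the class of $U\oplus U'$ is constant, by homotopy invariance. So $\xi$ agrees with $[Z_0\oplus U']$ modulo constant classes.

Lemma 3.4 replaces this object by a generic one of class in $\mathcal S$. Proposition 2.7 then moves it to a generic object of class $v$. Each step changes the class in $K_0$ by a constant class. The total difference from $\xi$ is numerically trivial, so it lies in $J(Y)(\mathbb C)$. ∎

**Theorem 4.3** (= Theorem 0.1). *The map $M(K)/R\to K_0(\mathcal Ku_K)_v$ is bijective.*

*Proof.* Let $\eta\in M(\mathbb C(M))$ be the generic point. We first show that for every $\delta\in J(Y)(\mathbb C)$ there is a rational map $\tau_\delta\colon M\dashrightarrow M$ with $[\tau_\delta(\eta)]=[\eta]+\delta$.

The set of such $\delta$ is closed under addition, by composition and specialization. At least one of $v\pm(1,-1)$ lies in $\mathcal S$. Pass to this class and back by Proposition 2.7, using a generic pair $G,G'$ of constant objects. This realizes $\delta=\pm([G]-[G'])$. By (M3), every generic point of $J(Y)(\mathbb C)$ is a sum of such differences, and every point is a sum of two generic points. So $\tau_\delta$ exists for all $\delta$.

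Each $\tau_\delta$ acts on $M(K)/R$ and translates classes in $K_0$ by $\delta$. Lemma 4.1, applied to $\eta$, shows that $\tau_{-\delta}\tau_\delta$ acts as the identity.

Given $\xi$, take $E$ and $\delta$ as in Lemma 4.2. By Lemma 4.1, exactly one $R$-class lies over $\xi+\delta$. Applying the bijection $\tau_{-\delta}$, we conclude that exactly one lies over $\xi$. ∎

## 5. Chow theory of the Abel–Jacobi fibres

In this section we compare zero-cycles on $Y$ and on the general Abel–Jacobi fibre $N$. The first lemma is a standard consequence of the Merkurjev–Suslin theorem.

**Lemma 5.1.** *The natural map $A_0(Y_K)\to K_0(Y_K)$ is injective. Its image is the kernel of $K_0(Y_K)\to K_0(Y_{\bar K})$, which is also the kernel of $K_0(\mathcal Ku_K)\to K_0(\mathcal Ku_{\bar K})$.*

*Proof.* Let $H$ be the hyperplane class. Since $Y$ has a point and $H\cdot\ell=1$, its integral motive splits as $\mathbb Z\oplus\mathbb Z(1)[2]\oplus\mathfrak m$.

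The étale cohomology of $\mathfrak m_{\bar K}$ with torsion coefficients vanishes in degrees at most $2$. Rationally, $\mathfrak m$ is a sum of the Lefschetz twist of $h_1(J(Y))$ and of the second and third powers of the Lefschetz motive [GG]. So its rational motivic cohomology of weight $2$ lies in degree $4$. Hence $H^i_{\text{ét}}(\mathfrak m_{\bar K},\mathbb Z(2))=0$ for $i\le3$.

By Hochschild–Serre, $H^3_{\text{ét}}(\mathfrak m_K,\mathbb Z(2))=0$, and $H^4_{\text{ét}}(\mathfrak m_K,\mathbb Z(2))$ injects into the same group over $\bar K$. For a smooth variety, $H^3_{\text{ét}}(-,\mathbb Z(2))=H^1(-,\mathcal K_2)$ and $\mathrm{CH}^2\subset H^4_{\text{ét}}(-,\mathbb Z(2))$ [Ka]. Therefore
$$H^1(Y_K,\mathcal K_2)=K^*\cdot H,\qquad \mathrm{CH}^2(Y_K)\hookrightarrow\mathrm{CH}^2(Y_{\bar K}).$$

The graded pieces of the codimension filtration on $K_0(Y_K)$ are $\mathrm{CH}^i$ for $i\le2$, and the cokernel of the Brown–Gersten–Quillen differential $H^1(Y_K,\mathcal K_2)\to\mathrm{CH}^3(Y_K)$. This differential vanishes, because $K^*\cdot H$ comes from $K_1(Y_K)$. So $\mathrm{CH}_0(Y_K)$ injects into $K_0(Y_K)$ and contains every class that dies over $\bar K$.

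It remains to note that $A_0(Y_{\bar K})=0$ and $K_0(Y_K)=K_0(\mathcal Ku_K)\oplus\mathbb Z^2$. ∎

Fix $E_0\in N(\mathbb C)$ and $y_0\in Y(\mathbb C)$. Since $N$ is Fano, $A_0(N_{\bar K})=0$. So by Lemma 5.1 the universal object defines a homomorphism
$$\alpha\colon A_0(N_K)\to A_0(Y_K).$$
It is induced by a correspondence, obtained by spreading out its value at the generic point of $N$.

**Theorem 5.2** (= Theorem 0.2). *Both maps*
$$N(K)/R\xrightarrow{\ E\,\mapsto\,E-E_0\ }A_0(N_K)\xrightarrow{\ \alpha\ }A_0(Y_K)$$
*are bijective. The inverse of $\alpha$ is induced by a rational map $\iota\colon Y\dashrightarrow N$.*

*Proof.* Rational curves in $M$ lie in Abel–Jacobi fibres. A point of $M(K)$ lies in $N$ exactly when its class over $\bar K$ is $[E_0]$. So the composite is bijective by Theorem 4.3 and Lemma 5.1.

Taking $K=\mathbb C(Y)$, we obtain a rational map $\iota$ with $\alpha(\iota(y)-E_0)=y-y_0$. Thus $\alpha\iota_*=\mathrm{id}$, and it remains to prove that $\ker\alpha=0$.

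By restriction and transfer, it suffices to do this for each prime $p$ when all finite extensions of $K$ have $p$-power degree. We claim that for such $K$ every element of $A_0(Y_K)$ has the form $y-y_0$ with $y\in Y(K)$.

We have $2A_0(Y_K)=0$, since $Y$ has a unirational parametrization of degree $2$. If $p$ is odd, it follows that $A_0(Y_K)=0$.

Let $p=2$, and let $z$ be an effective cycle of degree $2$. If $z$ is non-reduced or spans a line of $Y$, then $z-2y_0$ is twice a class and so vanishes. Otherwise its line meets $Y$ in a residual rational point $y$. Since $H^3=3y_0$, we get
$$z-2y_0=y_0-y=y-y_0.$$
So classes of the form $y-y_0$ are closed under sums and under transfers along quadratic extensions. Every finite extension of $K$ is a tower of quadratic ones, and the claim follows.

The claim also holds for each finite extension $K'$ of $K$. By the bijectivity of the composite, every point of $N(K')$ is $R$-equivalent to $\iota(y)$ for some $y\in Y(K')$. So $\iota_*$ is surjective, and $\ker\alpha=0$. ∎

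**Corollary 5.3.** *There is an integer $n$ such that, for every field $K\supset\mathbb C$, every zero-cycle of degree at least $n$ on $Y_K$ is rationally equivalent to an effective cycle.*

*Proof.* Write the class in $A_0(Y_{\mathbb C(N)})$ of the generic point of $N$ as $z_1-z_2$, with $z_1,z_2$ effective. As $A_0$ is killed by $2$, it equals $z-ny_0$, where $z=z_1+z_2$ and $n=\deg z$. By Theorem 5.2, every element of $A_0(Y_K)$ is a specialization of this class. Effective cycles specialize to effective cycles. ∎

## 6. Rationality and a birational Torelli theorem

In this section we prove the remaining results. Recall that a smooth projective complex variety $X$ has a decomposition of the diagonal exactly when $A_0(X_K)=0$ for all $K\supset\mathbb C$.

**Theorem 6.1** (= Theorem 0.3). *The variety $N$ is unirational, and conditions (1)–(4) of Theorem 0.3 are equivalent.*

*Proof.* The implication (1)⇒(2) is standard [CP]. The equivalence (2)⇔(3) is Theorem 5.2, and (3)⇔(4) is [V1].

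It remains to prove unirationality and (3)⇒(1). General fibres are stably birational to one another [LLPZ, Theorem 1.4(3)]. So we may take $N$ to lie over a $k_0$-generic point of $J(Y)(\mathbb C)$. The generic point $\eta$ of $N$ is then a generic point of $M$ in the sense of §1.3.

Choose a finite extension $K$ of $\mathbb C(N)$ over which $[\eta]=[E_0]$. If (3) holds, Lemma 5.1 allows us to take $K=\mathbb C(N)$. Let $V\subset\mathbb A^n$ be an affine variety with function field $K$, and let $R$ be the local ring of $\mathbb A^n$ at the generic point of $V$.

The constant object $E_0$ lifts to $R$, so $\eta$ lifts by Theorem 3.1. This gives an open subset $\Omega\subset\mathbb A^n$ meeting $V$, and a morphism $r\colon\Omega\to M$ whose value at the generic point of $V$ is $\eta$. The composite $\Omega\to J(Y)$ is constant, so $r$ takes values in $N$.

The map $r\colon\Omega\to N$ is dominant, so $N$ is unirational. When $K=\mathbb C(N)$, we may take $V$ open in $N$. Then $r$ restricts to the identity on $V\cap\Omega$, and $N$ is retract rational. ∎

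**Corollary 6.2** (= Corollary 0.4). *Let $Y$ be very general. Then $N$ is not stably rational. If $N$ is stably birational to the corresponding fibre $N'$ for a smooth cubic threefold $Y'$, then $Y\cong Y'$.*

*Proof.* By [EGS, Theorem 1.3], the class $\theta^4/4!$ is not algebraic. So $N$ is not even retract rational, by Theorem 6.1.

A stable birational equivalence between $N$ and $N'$, combined with Theorem 5.2, gives correspondences $\Gamma\in\mathrm{CH}^3(Y\times Y')$ and $\Gamma'\in\mathrm{CH}^3(Y'\times Y)$ whose composite acts as the identity on $\mathrm{CH}_0(Y_{\mathbb C(Y)})$. Hence $\Gamma'\circ\Gamma-\Delta_Y$ is supported on $D\times Y$ for a divisor $D$.

This relation is the only consequence of stable birationality used in Voisin's proof of [V3, Theorem 1.3(a)]. That proof shows that $\Gamma$ induces an isogeny $J(Y)\to J(Y')$, and then $Y\cong Y'$ by [V3, Theorem 4.1(a)]. ∎
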